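\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lab}{\mathcal{L}}
\newcommand{\Mon}{\mathcal{M}}
\newcommand{\Bc}{\mathcal{B}}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The dry ten Martini problem for circle map Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which spectral gaps are there when the window of length $\alpha$ in a Sturmian potential is replaced by a window of arbitrary length $\beta$. For every irrational frequency $\alpha$ and every positive coupling constant, the gap with label $l\alpha \bmod 1$ is open for all but exactly $|l|-1$ values of $\beta$. The Sturmian value is never among them. All gap labels have the form $l\alpha$ or $l\alpha-\beta$ modulo one, and for generic $\beta$ all of these occur. The key step is a characterization of closed gaps by invariant graphs of the Pr\"ufer angle. It holds for every bounded monotone sampling function, with any set of discontinuities.
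\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Fix an irrational $\alpha\in(0,1)$. Given $\beta\in(0,1)$ and $V\in\R$, let $H_{\alpha,\beta,V}$ act on $\ell^2(\Z)$ by
\begin{equation}\label{eq:H}
(H_{\alpha,\beta,V}\psi)(n):=\psi(n+1)+\psi(n-1)+V\chi_{[1-\beta,1)}(\{n\alpha\})\,\psi(n),
\end{equation}
where $\{x\}$ is the fractional part of $x$. We call this operator a \emph{circle map Hamiltonian} with \emph{window length} $\beta$ and \emph{coupling constant} $V$. The choice $\beta=\alpha$ gives the \emph{Sturmian Hamiltonians}.

Restrict the operator to the sites $0,\ldots,n-1$ and take the proportion of its eigenvalues which do not exceed $E$. As $n\to\infty$, this proportion converges to the \emph{integrated density of states (IDS)} $N(E)$. We use two of its standard properties, see \cite{DF22}.
\begin{enumerate}[label=(IDS\arabic*)]
\item The function $N$ is continuous and non-decreasing, and its range is $[0,1]$.
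\item The spectrum consists of those energies near which $N$ is not constant.
\end{enumerate}
The values of $N$ outside the spectrum are the \emph{gap labels}. They form a set $\Lab_{\alpha,\beta,V}$, which contains $0$ and $1$. For $\lambda\in(0,1)$, either $N^{-1}(\lambda)$ is a non-degenerate interval and $\lambda$ is a gap label, or $N^{-1}(\lambda)$ is a single point. Accordingly, we call the gap with label $\lambda$ \emph{open} or \emph{closed}. Throughout the paper,
\[
\Gamma:=\Z+\alpha\Z .
\]

\begin{thm}[Which gaps are there]\label{thm:main}
Let $\alpha\in(0,1)\setminus\Q$ and $V\in\R\setminus\{0\}$.
\begin{enumerate}
\item For every $l\in\Z\setminus\{0\}$, there are exactly $|l|-1$ values of $\beta\in(0,1)$ for which $\{l\alpha\}\notin\Lab_{\alpha,\beta,V}$. None of them equals $\alpha$.
\item For every $\beta\in(0,1)$,
\begin{equation}\label{eq:labels}
\Lab_{\alpha,\beta,V}\subseteq\big(\Gamma\cup(\Gamma-\sgn(V)\beta)\big)\cap[0,1].
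\end{equation}
\item Equality holds in \eqref{eq:labels} for all $\beta$ in a dense $G_\delta$ subset of $(0,1)$.
\end{enumerate}
\end{thm}

For $\beta=\alpha$, parts (a) and (b) give $\Lab_{\alpha,\alpha,V}=\Gamma\cap[0,1]$. This is the theorem of Band, Beckus and Loewy \cite{BBL24}, which our proof does not use. Part (a) settles the labels in $\Gamma$ for every window. For the remaining labels in \eqref{eq:labels}, our result is only generic in $\beta$. Some restriction is necessary, since such a label can be missing (Appendix~\ref{app:example}). We do not know whether equality holds in \eqref{eq:labels} for Lebesgue almost every $\beta$.

After a review of earlier work, we state three further theorems and deduce Theorem~\ref{thm:main} from them.

\subsection{The dry ten Martini problem}

The problem goes back to Kac and received its name from Simon \cite{Sim82}. The ten Martini problem (TMP) asks for Cantor spectrum. Its dry version (DTMP) asks whether every label allowed by the gap labelling theorem belongs to an open gap. Both were posed for the almost Mathieu operator, where the TMP was solved by Avila and Jitomirskaya \cite{AJ09} and the non-critical DTMP by Avila, You and Zhou \cite{AYZ23}.

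For Sturmian Hamiltonians the TMP was settled in \cite{BIST89}. Raymond \cite{Ray95} solved the DTMP for $V>4$. Small coupling was treated by Damanik and Gorodetski \cite{DG11} for the golden mean, and by Mei \cite{Mei14} for eventually periodic continued fractions. Damanik, Gorodetski and Yessen \cite{DGY16} reached all couplings for the golden mean. Finally, Band, Beckus and Loewy \cite{BBL24} covered all irrational $\alpha$ and all $V\neq0$. They encode the spectrum by a tree which does not depend on $V>0$, and use it to carry Raymond's result to all couplings. Sofer \cite{Sof26} adapted this approach to Sturmian graphs.

Much less is known for other windows. Damanik and Lenz \cite{DL06} proved zero measure Cantor spectrum for almost every $\beta$, and for every $\beta$ if $\alpha$ has bounded type. The gap labelling theorem \cite{BBG92} confines the labels to $\Gamma+\beta\Z$. By Theorem~\ref{thm:main}, at most two cosets of $\Gamma$ in this group are used.

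The potentials in \eqref{eq:H} are sampled from monotone functions, and these have their own literature. For continuous sawtooth-like functions with slope bounded from below, Kachkovskiy, Parnovski and Shterenberg \cite{KPS24} proved Cantor spectrum at Diophantine frequencies. Jitomirskaya and Stoiber \cite{JS26} obtained it for all irrational frequencies under a H\"older condition. Both works also allow certain unbounded functions, but the lower bound on the slope excludes step functions.

\subsection{Monotone sampling functions}

Let $\Mon$ be the set of bounded, non-constant, right-continuous and $1$-periodic functions $f:\R\to\R$ which are non-decreasing on $[0,1)$. For $f\in\Mon$, let $H_f$ be the Schr\"odinger operator with potential $n\mapsto f(n\alpha)$. Its IDS $N_f$ satisfies (IDS1) and (IDS2), and we denote its set of gap labels by $\Lab_f$. Let $D_f\subseteq\R$ be the set of discontinuities of $f$. The function $f$ jumps down at the integers, and up at all other points of $D_f$.

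\begin{thm}\label{thm:monotone}
Let $\alpha\in(0,1)\setminus\Q$ and $l\in\Z\setminus\{0\}$.
\begin{enumerate}
\item Every $f\in\Mon$ satisfies $\Lab_f\subseteq(D_f+\Gamma)\cap[0,1]$.
\item If $f\in\Mon$ takes more than $|l|$ values, then $\{l\alpha\}\in\Lab_f$.
\item Let $r\geq2$ and $v_1<\ldots<v_r$. Among the functions $f\in\Mon$ with range $\{v_1,\ldots,v_r\}$, exactly $\binom{|l|-1}{r-1}$ satisfy $\{l\alpha\}\notin\Lab_f$.
\end{enumerate}
\end{thm}

\begin{rem*}
If $f\in\Mon$ takes infinitely many values, then all labels in $\Gamma\cap[0,1]$ occur. They are dense, so the spectrum is a Cantor set. For bounded $f$, this removes the slope, regularity and arithmetic assumptions from the results of \cite{KPS24,JS26} quoted above. If in addition $D_f\subseteq\Gamma$, then $\Lab_f=\Gamma\cap[0,1]$.
\end{rem*}

\subsection{Invariant graphs of the Pr\"ufer angle}

Set
\[
M_s:=\begin{pmatrix}s&-1\\1&0\end{pmatrix},\qquad e(y):=\begin{pmatrix}\sin\pi y\\ \cos\pi y\end{pmatrix}.
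\]
If $\psi$ solves $H_f\psi=E\psi$, then $M_{E-f(n\alpha)}$ sends $(\psi(n),\psi(n-1))^T$ to $(\psi(n+1),\psi(n))^T$. The vector $M_se(y)$ is parallel to $e(P_s(y))$, where $P_s$ is the increasing diffeomorphism of $\R$ with $P_s(y+1)=P_s(y)+1$ and
\begin{equation}\label{eq:P}
P_s(0)=\tfrac12,\qquad P_s(y)=1+\tfrac1\pi\arctan(s-\cot\pi y)\quad\text{for }0<y<1.
\end{equation}
Integer values of the \emph{Pr\"ufer angle} $y$ correspond to zeros of the solution. At such values $P_s(y)$ does not depend on $s$.

\begin{defn}\label{def:graph}
Let $f\in\Mon$, $E\in\R$ and $l\in\Z\setminus\{0\}$. Put $m:=\lfloor l\alpha\rfloor$ and $F_x:=P_{E-f(x)}+m$. An \emph{invariant graph of degree $l$ at energy $E$} is a right-continuous function $Y:\R\to\R$ of locally bounded variation such that
\begin{equation}\label{eq:graph}
Y(x+1)=Y(x)+l,\qquad Y(x+\alpha)=F_x(Y(x)),\qquad x\in\R.
\end{equation}
It is called \emph{nodal} if $f$ takes finitely many values, $Y$ is a homeomorphism of $\R$, and $Y(D_f)\subseteq\Z$.
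\end{defn}

A nodal graph thus describes solutions which vanish whenever the phase hits a jump of $f$.

\begin{thm}\label{thm:nodal}
Let $f\in\Mon$ and $l\in\Z\setminus\{0\}$. The gap with label $\{l\alpha\}$ is closed if and only if there is a nodal graph of degree $l$ at some energy $E$. In that case $N_f^{-1}(\{l\alpha\})$ consists of the single point $E$.
\end{thm}

\subsection{Moving the window and proving Theorem~\ref{thm:main}}

For $V>0$ and $b\in(0,1)$, let $f_b\in\Mon$ be the periodic extension of $V\chi_{[b,1)}$. It corresponds to $\beta=1-b$. We abbreviate $N_b:=N_{f_b}$ and $\Lab_b:=\Lab_{f_b}$. The last ingredient concerns the labels which move with $b$.

\begin{thm}\label{thm:moving}
Let $V>0$, $t\in\Gamma$ and $I_t:=\{b\in(0,1):0<t+b<1\}$. Then $t+b\in\Lab_b$ for all $b$ in an open and dense subset of $I_t$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiplication by $(-1)^n$ conjugates $H_{\alpha,\beta,V}$ to $-H_{\alpha,\beta,-V}$. Hence $\Lab_{\alpha,\beta,V}=1-\Lab_{\alpha,\beta,-V}$, and we may assume $V>0$.

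The functions in $\Mon$ with range $\{0,V\}$ are precisely the $f_b$. So the count in (a) is the case $r=2$ of Theorem~\ref{thm:monotone}~(c). If $\beta=\alpha$, then both $-\alpha$ and $0$ are discontinuities. By \eqref{eq:P} and \eqref{eq:graph}, $Y(-\alpha)\in\Z$ implies $Y(0)\in\Z+\frac12$. There is therefore no nodal graph, and the gap is open by Theorem~\ref{thm:nodal}.

Part (b) is Theorem~\ref{thm:monotone}~(a) for $f_b$. For (c), discard the countably many values of $b$ coming from (a). Then discard, for each $t\in\Gamma$, the nowhere dense subset of $I_t$ left out by Theorem~\ref{thm:moving}. We have removed a meagre set, and equality holds in \eqref{eq:labels} on its complement.
\end{proof}

\subsection{An overview of the method}

The proofs use neither trace maps nor the combinatorics of spectral bands. We impose a Dirichlet condition at the downward jump of a periodic approximation. Jitomirskaya and Stoiber \cite{JS26} use the same Dirichlet eigenvalues to separate the periodic bands. We show that the Pr\"ufer angle of such an eigenfunction is a monotone function of the phase. The argument is modelled on the ordering of periodic orbits in Aubry--Mather theory, see \cite{Ban88}. In the limit we obtain a monotone invariant graph. Either it is hyperbolic and the gap is open, or a version of Denjoy's argument against wandering intervals shows that it is nodal.

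The role of zeros has precedents. For Hill's equation with a square wave potential, gaps close at energies where a solution vanishes at both jumps. This produces instability pockets, see \cite{BL95}. In a perturbative regime of smooth monotone potentials, \cite{KPS26} relates closed gaps to the vanishing of a localized eigenfunction at the jump. Comparison with invariant and semi-invariant graphs is a standard way to study plateaus of rotation numbers, see \cite{BJ09}.

Section~\ref{sec:graphs} shows that a closed gap produces a nodal graph, which already suffices to open all gaps in the Sturmian case. Section~\ref{sec:edge} gives the converse and proves Theorem~\ref{thm:monotone}. Section~\ref{sec:moving} is devoted to Theorem~\ref{thm:moving}.

\section{Invariant graphs and their connection to closed gaps}\label{sec:graphs}

\subsection{Notation and standard facts}

The map $(s,y)\mapsto P_s(y)$ is smooth, with
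\begin{equation}\label{eq:derivatives}
\partial_yP_s(y)=\|M_se(y)\|^{-2},\qquad \partial_sP_s(y)=\tfrac1\pi\sin^2(\pi y)\,\|M_se(y)\|^{-2}.
\end{equation}
In particular, $\partial_yP_s=1$ at the integers. From \eqref{eq:P} we read off
\begin{gather}
P_s\leq P_{s'}\leq P_s+1\quad\text{for }s\leq s',\qquad |P_s(y)-y-\tfrac12|<1,\label{eq:compare}\\
P_s(\tfrac34)<\tfrac34\quad\text{for }s<-2,\qquad P_s(\tfrac14)>\tfrac54\quad\text{for }s>2.\label{eq:extreme}
\end{gather}

Given $f\in\Mon$ and $E$, write $A_x:=M_{E-f(x)}$ and $\Phi_x:=P_{E-f(x)}$. An upper index denotes composition along the rotation, as in $\Phi^n_x:=\Phi_{x+(n-1)\alpha}\circ\cdots\circ\Phi_x$. The argument $x-$ indicates a left limit. For a $1$-periodic function $\phi$ and $n\geq0$, put
\[
S_n\phi(x):=\sum_{i=0}^{n-1}\phi(x+i\alpha),\qquad S_{-n}\phi(x):=-S_n\phi(x-n\alpha).
\]
The symbol $p/q$ always stands for a continued fraction convergent of $\alpha$.

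The sequences $(f(x+n\alpha))_{n\in\Z}$ and their left limits in $x$ form the \emph{hull} of the potential. The shift on the hull is minimal and uniquely ergodic. We rely on the following classical results.

\begin{prop}\label{prop:standard}
Let $f\in\Mon$ and $E\in\R$.
\begin{enumerate}
\item \textup{(Oscillation theory \cite{DF22})} $N_f(E)=\lim_{n\to\infty}\Phi^n_x(y)/n$ for all $x,y\in\R$.
\item \textup{(Johnson's theorem \cite{Joh86,DF22})} $E\notin\sigma(H_f)$ if and only if there is a $c>0$ with $\|A^n_x\|\geq ce^{cn}$ for all $x\in\R$ and $n\in\N$. In that case there is an invariant direction, the unstable one, which depends continuously on the point of the hull. It attracts a neighbourhood of uniform size at a uniform exponential rate.
\item \textup{(Denjoy--Koksma inequality \cite{Her79})} If $\phi$ is $1$-periodic and of bounded variation, then $|S_q\phi(x)-q\int_0^1\phi|\leq\Var\phi$ for all $x$. Moreover, $S_n\phi/n\to\int_0^1\phi$ uniformly.
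\item \textup{(\cite[Ch.~11 and 12]{KH95})} The rotation number of a lifted circle homeomorphism is continuous and monotone in the map. If $T_1<T_2$ pointwise and one of the two rotation numbers is irrational, then they differ. A $C^1$ circle diffeomorphism with irrational rotation number and derivative of bounded variation is topologically conjugate to a rotation.
\end{enumerate}
\end{prop}

By part (a), an invariant graph of degree $l$ at energy $E$ forces
\begin{equation}\label{eq:IDSgraph}
N_f(E)=l\alpha-m=\{l\alpha\}.
\end{equation}

\subsection{Neutral graphs}

To an invariant graph $Y$ we attach the function
\[
\phi(x):=\log F_x'(Y(x)).
\]
It is $1$-periodic and of bounded variation. We call $Y$ \emph{neutral} if $\int_0^1\phi=0$. We measure the jumps of $Y$ and their images by
\[
\Delta(x):=|Y(x)-Y(x-)|,\qquad \Delta^*(x):=|F_x(Y(x))-F_x(Y(x-))|.
\]
If $f$ is continuous at $x$, then $\Delta(x+\alpha)=\Delta^*(x)$.

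\begin{lem}\label{lem:neutral}
Let $Y$ be an invariant graph at energy $E$.
\begin{enumerate}
\item If $E\in\sigma(H_f)$, then $Y$ is neutral.
\item If $Y$ is neutral, then $|S_{\pm q}\phi|\leq\Var\phi$ for all $q$. Both series $\sum_{i\geq1}e^{S_{\pm2i}\phi(x)}$ diverge uniformly in $x$.
\item Let $Y$ be neutral and $x_n:=x+n\alpha$. Suppose that $\Delta(x_{n+1})\geq\Delta^*(x_n)$ for all $n\geq0$, or that $\Delta(x_{n+1})\leq\Delta^*(x_n)$ for all $n<0$. Then $Y$ is continuous at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{eq:derivatives}, $\|A^n_xe(Y(x))\|^2=e^{-S_n\phi(x)}$. Since $\det A^n_x=1$, this gives $\|A^n_x\|^2\geq e^{|S_n\phi(x)|}$. If $\int_0^1\phi\neq0$, then $E\notin\sigma(H_f)$ by Proposition~\ref{prop:standard}~(b) and (c).

(b) The first claim is the Denjoy--Koksma inequality. The second follows because $\phi$ is bounded and one of $q$ and $q+1$ is even.

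(c) Bounded variation gives $\sum_{n\in\Z}\Delta(x_n)<\infty$. The functions $\log F'_x$ are uniformly Lipschitz, so
\[
\Delta^*(x_n)=\Delta(x_n)\exp\big(\phi(x_n)+O(\Delta(x_n))\big).
\]
Multiplying along the orbit and using (b), we get $\Delta(x)\leq C\Delta(x_q)$ in the first case and $\Delta(x)\leq C\Delta(x_{-q})$ in the second. Here $C$ does not depend on $q$, and $\Delta(x_{\pm q})\to0$.
\end{proof}

\subsection{Graphs from periodic approximations}\label{subsec:periodic}

The following construction is used twice. Fix $l\neq0$. Let $f^{(q)}$ be uniformly bounded $1$-periodic functions, constant on each interval $[\frac iq,\frac{i+1}q)$, which converge to $f$ almost everywhere. Put
\[
\Pi_{q,E}:=P_{E-f^{(q)}((q-1)p/q)}\circ\cdots\circ P_{E-f^{(q)}(p/q)}\circ P_{E-f^{(q)}(0)},\qquad k:=lp-mq.
\]
Since $k/q\to\{l\alpha\}$, we have $1\leq k\leq q-1$ for large $q$. The function $\Pi_{q,E}(y)-y$ oscillates by less than one. Thus \eqref{eq:extreme} gives, for all $y$,
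\begin{equation}\label{eq:range}
\Pi_{q,E}(y)-y<k\ \text{ if }E<\inf f^{(q)}-2,\qquad \Pi_{q,E}(y)-y>k\ \text{ if }E>\sup f^{(q)}+2.
\end{equation}

Suppose that $E_q\in\R$ and $y_q\in[0,1)$ satisfy $\Pi_{q,E_q}(y_q)=y_q+k$. Then there is a function $Y_q$, constant on each $[\frac iq,\frac{i+1}q)$, with $Y_q(0)=y_q$ and
\begin{equation}\label{eq:periodicgraph}
Y_q(x+1)=Y_q(x)+l,\qquad Y_q(x+\tfrac pq)=P_{E_q-f^{(q)}(x)}(Y_q(x))+m.
\end{equation}
The two rules are consistent because both give $Y_q(p)=y_q+lp$.

The energies $E_q$ are bounded by \eqref{eq:range}. Assume that the variation of $Y_q$ on $[0,1]$ is bounded as well. By Helly's theorem, along a subsequence $E_q\to E$ and $Y_q\to Y$ almost everywhere and in $L^1_{\mathrm{loc}}$, where $Y$ is right-continuous and of locally bounded variation. Passing to the limit in $L^1_{\mathrm{loc}}$ gives \eqref{eq:graph} almost everywhere, and hence everywhere by right-continuity. So $Y$ is an invariant graph of degree $l$. The chain rule and bounded convergence yield
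\begin{equation}\label{eq:exponentlimit}
\int_0^1\phi=\lim\frac1q\log\Pi_{q,E_q}'(y_q).
\end{equation}

\begin{lem}\label{lem:existence}
For all $f\in\Mon$ and $l\neq0$, there is a monotone invariant graph $Y$ of degree $l$ such that $0$ lies in the closed interval with endpoints $Y(0-)$ and $Y(0)$.
\end{lem}

\begin{proof}
Take $f^{(q)}(x):=f(\lfloor qx\rfloor/q)$ and $y_q:=0$. By \eqref{eq:range}, there is an $E_q$ with $\Pi_{q,E_q}(0)=k$. Let $x\in\frac1q\Z$ and $x':=x+\frac1q$. We claim that
\[
Y_q(x'+\tfrac pq)\leq P_{E_q-f(x)}(Y_q(x'))+m.
\]
If $x'\notin\Z$, this follows from $f(x')\geq f(x)$. If $x'\in\Z$, then $Y_q(x')\in\Z$, so the value of the potential is irrelevant and equality holds.

Consequently, if the inequality $Y_q(x+\frac1q)\leq Y_q(x)$ holds at $x$, then it holds at $x+\frac pq$. It also holds at $x\pm1$. As $p$ and $q$ are coprime, it holds either on all of $\frac1q\Z$ or nowhere. In both cases $Y_q$ is monotone, so its variation on $[0,1]$ is $|l|$. Since $Y_q(0)=0$, the limit $Y$ has the stated properties.
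\end{proof}

\subsection{From a closed gap to a nodal graph}

\begin{lem}[Rigidity]\label{lem:rigidity}
Let $Y$ be a monotone invariant graph such that $0$ lies in the closed interval with endpoints $Y(0-)$ and $Y(0)$. If $Y$ is neutral, then it is nodal.
\end{lem}

\begin{proof}
\underline{Step 1:} We show that $Y$ is continuous. Note that $F_x\leq F_{x-}$ for $x\notin\Z$.

Suppose $l<0$, so that $Y$ is non-increasing. For $x\notin\Z$,
\[
Y((x+\alpha)-)\geq F_x(Y(x-))\geq F_x(Y(x))=Y(x+\alpha),
\]
and hence $\Delta(x+\alpha)\geq\Delta^*(x)$. The forward orbit of $\alpha$ avoids $\Z$, so $\Delta(\alpha)=0$ by Lemma~\ref{lem:neutral}~(c). On the other hand, $Y(0)\leq0\leq Y(0-)$ gives $Y(\alpha)\leq m+\frac12\leq Y(\alpha-)$. Both of these are equalities only if $Y(0)=Y(0-)=0$. Thus $\Delta^*(0)=0$, and $\Delta(x+\alpha)\geq\Delta^*(x)$ holds for all $x$. Now Lemma~\ref{lem:neutral}~(c) applies at every point.

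Suppose $l>0$. For $x\notin\Z$,
\[
F_x(Y(x-))\leq Y((x+\alpha)-)\leq Y(x+\alpha)=F_x(Y(x)),
\]
and hence $\Delta(x+\alpha)\leq\Delta^*(x)$. Lemma~\ref{lem:neutral}~(c) gives $\Delta(0)=0$. Then $Y(0-)=Y(0)=0$, and so $\Delta(\alpha)=0$. Again the inequality holds for all $x$, and $Y$ is continuous.

If $x\in D_f$ and $Y(x)\notin\Z$, then $Y$ would jump at $x+\alpha$ by \eqref{eq:derivatives}. Therefore $Y(D_f)\subseteq\Z$.

\underline{Step 2:} We show that $f$ is a step function and that $Y$ is strictly monotone. Let $df^c\geq0$ be the non-atomic part of the Stieltjes measure of $f$. Define two non-negative measures on $\R/\Z$ by
\[
d\nu:=\sgn(l)\,dY,\qquad d\tau(x):=(\partial_sP_s)(Y(x))\big|_{s=E-f(x)}\,df^c(x).
\]
Apply the chain rule for Stieltjes measures to \eqref{eq:graph}. By Step 1 there are no jump terms, and so
\begin{equation}\label{eq:transport}
d\nu(x+\alpha)=e^{\phi(x)}\,d\nu(x)-\sgn(l)\,d\tau(x).
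\end{equation}
For $n\in\Z$ let $a_n:=\int e^{S_n\phi}\,d\nu$. Then $a_n\geq0$ and $a_0=|l|$. Integrating $e^{S_n\phi(x+\alpha)}$ against \eqref{eq:transport} gives
\[
a_{n+1}-a_n=\sgn(l)\int e^{S_n\phi(x+\alpha)}\,d\tau(x).
\]
Sum over $n\geq0$ if $l<0$, and over $n<0$ if $l>0$. In both cases
\[
\int\sum_ne^{S_n\phi(x+\alpha)}\,d\tau(x)\leq|l|.
\]
The integrand is infinite everywhere by Lemma~\ref{lem:neutral}~(b). Hence $\tau=0$.

By \eqref{eq:transport}, the support of $\nu$ is now invariant under the rotation. It is non-empty, so it is the whole circle and $Y$ is a homeomorphism. In particular, $Y^{-1}(\Z)$ has exactly $|l|$ points in $[0,1)$. By $\tau=0$ and \eqref{eq:derivatives}, the non-atomic measure $df^c$ is concentrated on this finite set, so it vanishes. Since also $D_f\subseteq Y^{-1}(\Z)$, the function $f$ takes finitely many values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nodal}, necessity of a nodal graph]
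Suppose that the gap with label $\{l\alpha\}$ is closed. Take the graph $Y$ of Lemma~\ref{lem:existence}. By \eqref{eq:IDSgraph}, its energy is the only point of $N_f^{-1}(\{l\alpha\})$, and this point lies in the spectrum. So $Y$ is neutral by Lemma~\ref{lem:neutral}~(a), and nodal by Lemma~\ref{lem:rigidity}.
\end{proof}

\section{Open gaps and the proof of Theorem~\ref{thm:monotone}}\label{sec:edge}

\subsection{The shear along a neutral graph}

Let $Y$ be an invariant graph. The coordinate
\[
w_x(y):=-\cot\pi(y-Y(x))
\]
maps each component of $\R\setminus(Y(x)+\Z)$ increasingly onto $\R$, with derivative at least $\pi$. In these coordinates $F^n_x$ is a M\"obius map fixing infinity, so it is affine. Comparing derivatives at $Y(x)$ identifies its slope, and we may write
\begin{equation}\label{eq:affine}
w_{x+n\alpha}(F^n_x(y))=e^{-S_n\phi(x)}\big(w_x(y)+B_n(x)\big).
\end{equation}
We call $B_n(x)$ the \emph{shear}. Inserting $w_x(Y(x)+h)=-\frac1{\pi h}+O(h)$ in \eqref{eq:affine} gives
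\begin{equation}\label{eq:nonlinearity}
\frac{(F^n_x)''}{(F^n_x)'}(Y(x))=2\pi B_n(x).
\end{equation}

\begin{lem}\label{lem:shear}
Let $Y$ be a neutral graph of degree $l$ at energy $E$. Suppose that $N_f(E_0)=N_f(E)$ for some $E_0<E$, and put $G_x:=P_{E_0-f(x)}+m$.
\begin{enumerate}
\item There are $c>0$ and $Z:\R\to\R$ with $Z(x+\alpha)=G_x(Z(x))$ and $Y-1+c\leq Z\leq Y-c$.
\item As $q\to\infty$, we have $B_q\to+\infty$ uniformly. Hence, for every $\eta>0$ and all large $q$,
\[
F^q_x(Y(x)+\eta)\geq Y(x+q\alpha)+1-\eta,\qquad x\in\R.
\]
\end{enumerate}
If instead $E_0>E$, then \textup{(a)} holds with $Y+c\leq Z\leq Y+1-c$. Moreover, $B_q\to-\infty$ uniformly, and $F^q_x(Y(x)-\eta)\leq Y(x+q\alpha)-1+\eta$ for all large $q$.
\end{lem}

\begin{proof}
We treat $E_0<E$. The other case follows by reversing the inequalities. We have $G_x\leq F_x$. Since $y$ and $P_s(y)$ are never both integers, \eqref{eq:derivatives} and compactness give a $c_0>0$ with
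\begin{equation}\label{eq:twostep}
G^2_x\leq F^2_x-c_0,\qquad x\in\R.
\end{equation}

(a) The right-continuous functions $Z_n(x):=G^n_{x-n\alpha}(Y(x-n\alpha))$ form a non-increasing sequence with $Z_0=Y$. We claim that $Z_n\geq Y-1$.

Otherwise $Z_n<Y-1$ on $I+\Z$ for some $n$ and some interval $I$. Consider a $G$-orbit which is at most $Y-i$ at some time, where $i\in\Z$. It stays so at all later times. If $n$ steps later the phase lies in $I+\Z$, then by that time the orbit is at most $Y-i-1$. The rotation visits $I+\Z$ with bounded gaps, so the orbit falls behind $Y$ at a linear rate. By Proposition~\ref{prop:standard}~(a), this contradicts $N_f(E_0)=N_f(E)$.

Thus $Z:=\lim Z_n$ exists, is $G$-invariant, and satisfies $Y-1\leq Z\leq Y$. By \eqref{eq:twostep},
\[
F^2_x(Y(x)-1)\leq Z(x+2\alpha)\leq F^2_x(Z(x))-c_0\leq Y(x+2\alpha)-c_0 .
\]
This gives $Z\leq Y-c_0$. It also gives $Z\geq Y-1+c$ for some $c>0$, because the maps $F^2_x$ are uniformly Lipschitz.

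(b) By (a), the function $\zeta(x):=w_x(Z(x))$ is bounded. Fix $x$, let $x_n:=x+n\alpha$, and put
\[
u_n:=e^{S_n\phi(x)}\big(w_{x_n}(F^n_x(Z(x)))-\zeta(x_n)\big)=\zeta(x)+B_n(x)-e^{S_n\phi(x)}\zeta(x_n).
\]
Then $u_0=0$, and \eqref{eq:affine} gives
\[
u_{n+j}-u_n=e^{S_{n+j}\phi(x)}\big(w_{x_{n+j}}(F^j_{x_n}(Z(x_n)))-\zeta(x_{n+j})\big).
\]
This is non-negative for $j=1$. For $j=2$ it is at least $c_0e^{S_{n+2}\phi(x)}$, by \eqref{eq:twostep}. So $u_n\to\infty$ uniformly in $x$ by Lemma~\ref{lem:neutral}~(b). The same lemma shows that $u_q-B_q(x)$ is bounded, and hence $B_q\to+\infty$ uniformly. The last claim follows from \eqref{eq:affine} and the bound on $S_q\phi$.
\end{proof}

\subsection{From a nodal graph to a closed gap}

\begin{proof}[Proof of Theorem~\ref{thm:nodal}, sufficiency of a nodal graph]
Let $Y$ be a nodal graph of degree $l$ at energy $E$, and define
\[
T(y):=Y(Y^{-1}(y)+\alpha)=P_{E-f(Y^{-1}(y))}(y)+m.
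\]
The function $f\circ Y^{-1}$ jumps only at integers. There, neither $P_s$ nor $\partial_yP_s$ depends on $s$. So $T$ is a piecewise smooth $C^1$ diffeomorphism with $T(y+l)=T(y)+l$.

We have $S_n\phi(x)=\log(T^n)'(Y(x))$, and $(T^n)'$ has mean one over a period. Hence each $S_n\phi$ has a zero, and $Y$ is neutral by Proposition~\ref{prop:standard}~(c).

For all but finitely many $x\in[0,1)$, the map $T^q$ agrees with $F^q_x$ near $Y(x)$. By \eqref{eq:nonlinearity},
\[
2\pi\int_0^{|l|}B_q(Y^{-1}(y))\,dy=\int_0^{|l|}\big(\log(T^q)'\big)'(y)\,dy=0,
\]
because $\log(T^q)'$ is Lipschitz and periodic. So $B_q$ tends uniformly neither to $+\infty$ nor to $-\infty$. By Lemma~\ref{lem:shear}, no $E_0\neq E$ satisfies $N_f(E_0)=N_f(E)$. In view of \eqref{eq:IDSgraph}, this completes the proof.
\end{proof}

\subsection{Counting the closed gaps}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}~(b) and (c)]
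A function in $\Mon$ with $r$ values has $r$ discontinuities in $[0,1)$. A nodal graph of degree $l$ takes an integer value at exactly $|l|$ points of $[0,1)$. Thus (b) follows from Theorem~\ref{thm:nodal}.

For (c), consider $|l|$-periodic functions $g$ on $\R\setminus\Z$ which are constant between consecutive integers. Call $g$ a \emph{pattern} if it takes exactly the values $v_1,\ldots,v_r$, in this order, as $y$ moves from $0$ to $l$. There are $\binom{|l|-1}{r-1}$ patterns.

Given a pattern, put $T_E(y):=P_{E-g(y)}(y)+m$, extended continuously to the integers. This is the lift of a $C^1$ diffeomorphism of $\R/l\Z$ with Lipschitz derivative. The number $\lim T_E^n(0)/n$ depends continuously on $E$. By \eqref{eq:P} and \eqref{eq:extreme}, it equals $m$ for very negative $E$ and $m+1$ for large $E$. So it equals $l\alpha$ for some $E$. This $E$ is unique by Proposition~\ref{prop:standard}~(d), since $T_E^2(y)$ is strictly increasing in $E$ for every $y$.

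By the same proposition, there is a homeomorphism $Y$ of $\R$ with
\[
Y(0)=0,\qquad Y(x+1)=Y(x)+l,\qquad Y(x+\alpha)=T_E(Y(x)).
\]
These conditions determine $Y$ on the dense set $\Gamma$, so $Y$ is unique. Let $f$ be the right-continuous version of $g\circ Y$. Then $f\in\Mon$ has range $\{v_1,\ldots,v_r\}$, and $Y$ is a nodal graph for it. Hence $\{l\alpha\}\notin\Lab_f$.

Conversely, let $f\in\Mon$ have this range and satisfy $\{l\alpha\}\notin\Lab_f$. Theorem~\ref{thm:nodal} determines an energy $E$ and provides a nodal graph $Y$. Subtracting an integer, we arrange $Y(0)=0$, and then $Y$ is unique by \eqref{eq:graph}. The function $g:=f\circ Y^{-1}$ is a pattern. The two constructions are inverse to each other, which proves (c).
\end{proof}

\subsection{The possible labels}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}~(a)]
Let $E\notin\sigma(H_f)$. The map from $x$ to the hull is right-continuous and has left limits. By Proposition~\ref{prop:standard}~(b), the unstable direction is therefore spanned by $e(X(x))$, where $X:\R\to\R$ is $1$-periodic, right-continuous and has left limits. The function
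\[
j(x):=\Phi_x(X(x))-X(x+\alpha)
\]
has the same properties and is integer valued. So it is a step function. We have $\Phi^n_x(X(x))=X(x+n\alpha)+S_nj(x)$, and hence $N_f(E)=\int_0^1j$.

For a coset $O\in\R/\Gamma$, let $\kappa(O)\in\Z$ be the sum of the jumps $j(x)-j(x-)$ over $x\in O\cap[0,1)$. Choose a point $x_O$ in each coset. Periodicity and summation by parts give
\begin{equation}\label{eq:kappa}
\sum_O\kappa(O)=0,\qquad N_f(E)\in\Gamma-\sum_O\kappa(O)\,x_O .
\end{equation}

Fix $O$ and put $x_n:=x_O+n\alpha$. For large $n$, we have $\kappa(O)=S_{2n}j(x_{-n})-S_{2n}j(x_{-n}-)$. The jumps of $X$ at $x_{\pm n}$ tend to zero, since only finitely many jumps per period exceed a given size. As the unstable direction attracts uniformly, we obtain
\[
\kappa(O)=\Phi^{2n}_{x_{-n}}(y_n)-\Phi^{2n}_{x_{-n}-}(y_n)+o(1),\qquad y_n:=X(x_{-n}).
\]
If $O$ misses $D_f$, the two compositions agree and $\kappa(O)=0$. By \eqref{eq:compare}, we have $\Phi_x\leq\Phi_{x-}$ for $x\notin\Z$, and $\Phi_x\leq\Phi_{x-}+1$ for $x\in\Z$. An orbit meets $\Z$ at most once. Therefore $\kappa(O)\leq0$ for $O\neq\Gamma$, and $\kappa(\Gamma)\leq1$.

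By \eqref{eq:kappa}, only two cases remain. Either all $\kappa(O)$ vanish, and $N_f(E)\in\Gamma$. Or $\kappa(\Gamma)=1$ and $\kappa(O)=-1$ for a single other coset $O$, while the rest vanish. Then $O$ meets $D_f$, and $N_f(E)\in O$.
\end{proof}

\section{Proof of Theorem~\ref{thm:moving}}\label{sec:moving}

Fix $V>0$. We start from the values $b=\{-J\alpha\}$ with $J\in\N$, for which both jumps of $f_b$ lie on one orbit. At such a value the moving label $t+b$ belongs to $\Gamma$. If its gap is open, we show that a part of this gap follows the moving label when $b$ is perturbed. If it is closed, we find a nearby value of the same form at which it is open.

We repeatedly use the following consequence of \eqref{eq:compare} and Proposition~\ref{prop:standard}~(a):
\begin{equation}\label{eq:lipschitz}
N_b\leq N_{b+\delta}\leq N_b+\delta,\qquad 0<b<b+\delta<1.
\end{equation}

\subsection{Splitting an open gap}

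\begin{lem}\label{lem:edgegraph}
Let $b=\{-J\alpha\}$ with $J\in\N$, and let $l\neq0$ satisfy $\{l\alpha\}\in\Lab_b$. Then $f_b$ has a neutral graph $Y$ of degree $l$ with $Y(b-)=Y(b)\notin\Z$.
\end{lem}

\begin{proof}
We apply Subsection~\ref{subsec:periodic} with $f^{(q)}:=f_{\{-Jp/q\}}$. By \eqref{eq:range}, there is an $E_q$ with $\min_y(\Pi_{q,E_q}(y)-y)=k$. Let $y_q\in[0,1)$ be a minimizer, so that $\Pi'_{q,E_q}(y_q)=1$.

To bound the variation, let $d_n$ be the signed jump of $Y_q$ at $np/q$. Then $d_1+\ldots+d_q=l$. The function $f^{(q)}$ is continuous at $np/q$ for $1\leq n<q-J$. For these $n$, the same map $P_s+m$ acts on both sides of the jump. Hence $d_1,\ldots,d_{q-J}$ lie in a common interval $[i,i+1]$ with $i\in\Z$. By \eqref{eq:compare}, we always have $|d_{n+1}-d_n|<2$. So the other $J$ jumps lie within distance $2J$ of that interval. For large $q$, the sum can equal $l$ only if $i\in\{-1,0\}$. Thus $d_1,\ldots,d_{q-J}$ have a common sign, and the variation of $Y_q$ on $[0,1]$ is at most $|l|+2J(2J+1)$.

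Pass to a subsequence on which this sign is constant. The limit $Y$ is neutral by \eqref{eq:exponentlimit}. The $J$ exceptional jump points converge to the points of $\{b+\alpha,\ldots,b+J\alpha\}+\Z$. So $Y$ is monotone, always in the same direction, on every interval avoiding this set.

The function $f_b$ is continuous at $b-n\alpha$ and at $n\alpha$ for all $n\geq1$. By Lemma~\ref{lem:neutral}~(c), $Y$ is continuous at $b$ and at $\alpha$.

Assume that $Y(b)\in\Z$. Then \eqref{eq:graph} shows that $Y$ is continuous at $b+\alpha,\ldots,b+J\alpha$. Hence $Y$ is monotone on $\R$ and continuous at $0$. Continuity at $\alpha$ then forces $Y(0)\in\Z$. Lemma~\ref{lem:rigidity} shows that $Y-Y(0)$ is nodal. By Theorem~\ref{thm:nodal}, this contradicts $\{l\alpha\}\in\Lab_b$.
\end{proof}

\begin{lem}\label{lem:splitting}
Let $b=\{-J\alpha\}$ with $J\in\N$, and let $\lambda\in\Lab_b\cap\Gamma\cap(0,1)$. Then $\lambda+\delta\in\Lab_{b+\delta}$ holds for all small $\delta>0$, or it holds for all small $\delta<0$.
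\end{lem}

\begin{proof}
Let $Y$ be the graph of Lemma~\ref{lem:edgegraph} for the label $\lambda$, and let $E$ be its energy. The gap is open, so there is an $E_0\neq E$ with $N_b(E_0)=N_b(E)=\lambda$. Suppose first that $E_0<E$, and take $Z$ and $c$ from Lemma~\ref{lem:shear}.

Since $Y(b)\notin\Z$, we have $P_E(Y(b))+m>P_{E-V}(Y(b))+m=Y(b+\alpha)$. By right-continuity, there are $\eta\in(0,c)$ and $\delta_0\in(0,1-b)$ such that
\begin{equation}\label{eq:kick}
P_E(Y(x)-\eta)+m\geq Y(x+\alpha)+\eta,\qquad x\in[b,b+\delta_0)+\Z.
\end{equation}
Fix $q$ as in Lemma~\ref{lem:shear}~(b) for this $\eta$. Let $\delta\in(0,\delta_0)$ be so small that successive visits of the rotation to $I:=[b,b+\delta)+\Z$ are more than $2q$ steps apart. The function $f_{b+\delta}$ vanishes on $I$ and agrees with $f_b$ elsewhere.

Let $x\in I$. Start at the phase $x-q\alpha$ with the angle $Z(x-q\alpha)$, which is at least $Y(x-q\alpha)-1+\eta$. Apply the maps $P_{E-f_{b+\delta}(\cdot)}+m$ along the orbit.
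\begin{itemize}
\item After $q$ steps the angle is at least $Y-\eta$, by Lemma~\ref{lem:shear}~(b).
\item After the next step it is at least $Y+\eta$, by \eqref{eq:kick}.
\item After $q$ further steps it is at least $Y+1-\eta\geq Z+1+(c-\eta)$.
\end{itemize}
Because of the margin $c-\eta>0$, the final angle is still at least $Z+1$ if $E$ is replaced by a sufficiently close $E_1\in(E_0,E)$. The choice of $E_1$ is uniform in $x\in I$.

At energy $E_1$, every single step preserves the inequalities $y\geq Z+i$ with $i\in\Z$. This holds because $E_1-f_{b+\delta}\geq E_0-f_b$. The time windows of length $2q+1$ around different visits to $I$ do not overlap. So an orbit gains one unit relative to $Z$ for every visit. The visits have frequency $\delta$, and therefore
\[
N_{b+\delta}(E_1)\geq\lambda+\delta\geq N_{b+\delta}(E),
\]
where the second inequality is \eqref{eq:lipschitz}. Hence $N_{b+\delta}=\lambda+\delta$ on $[E_1,E]$.

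If $E_0>E$, we use $P_{E-V}(Y(b-))+m<Y((b+\alpha)-)$, the set $I:=[b-\delta,b)+\Z$ and the second version of Lemma~\ref{lem:shear}. All inequalities are reversed, and one unit is lost at every visit. This gives $N_{b-\delta}=\lambda-\delta$ on an interval $[E,E_1]$ for all small $\delta>0$.
\end{proof}

\subsection{Leaving a closed gap}

We first show that at a closed gap the transfer matrices are conjugate to the identity. Put $U:=\left(\begin{smallmatrix}0&0\\-1&0\end{smallmatrix}\right)$, so that $M_{s+\varepsilon}=M_s(\mathbf 1+\varepsilon U)$.

\begin{lem}\label{lem:conjugacy}
Let $b=\{-J\alpha\}$ with $J\in\N$, and let $Y$ be a nodal graph for $f_b$ at energy $E$. Then there are a bounded, piecewise smooth, $1$-periodic map $\Bc:\R\to\mathrm{PSL}(2,\R)$ and a vector $u\neq0$ such that, for all $x$,
\[
A_x\Bc(x)=\Bc(x+\alpha)\qquad\text{and}\qquad \Bc(x)u\text{ is parallel to }e(Y(x)).
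\]
\end{lem}

\begin{proof}
The reflection $x\mapsto b-x$ preserves $f_b$ away from its jumps. Modulo one, it sends $b+n\alpha$ to $b+(J-n)\alpha$. So the word $(f_b(b+n\alpha))_{n=1}^{J-1}$ is a palindrome. Take a non-zero solution $\psi$ for the potential $f_b(b+n\alpha)$ with $\psi(0)=0$. Since $Y$ is nodal, $\psi(J)=0$. By the symmetry, $|\psi(J-1)|=|\psi(1)|=|\psi(-1)|$.

Thus $W:=A^J_{b-}$ maps $(0,1)^T$ to $\pm(0,1)^T$, and so it commutes with $U$. It follows that
\[
A^{J+1}_b=M_EW(\mathbf 1-VU)=M_E(\mathbf 1-VU)W=A^{J+1}_{b-}.
\]
The matrices $K_i:=A^i_b(A^i_{b-})^{-1}$ therefore satisfy
\[
K_0=K_{J+1}=\mathbf 1,\qquad K_{i+1}A_{(b+i\alpha)-}=A_{b+i\alpha}K_i .
\]
Moreover, $K_i$ fixes the direction of $e(Y(b+i\alpha))$, because $Y$ is continuous.

Let $R:\R\to\mathrm{SL}(2,\R)$ be a right-continuous step function with $R(x)=K_iR(x-)$ for $x\in b+i\alpha+\Z$ and $1\leq i\leq J$, and with no other jumps. By the relations above, the step functions
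\[
C_\alpha:=R(x+\alpha)^{-1}A_xR(x),\qquad C_1:=R(x+1)^{-1}R(x)
\]
have no jumps, so they are constant. They commute, since both of their products equal $R(x+\alpha+1)^{-1}A_xR(x)$. Hence they generate a homomorphism $\gamma\mapsto C_\gamma$ from $\Gamma$ to $\mathrm{PSL}(2,\R)$.

Let $\xi(x)$ be the direction of $R(x)^{-1}e(Y(x))$. It is continuous and non-constant, and $\xi(x+\gamma)=C_\gamma\xi(x)$ for $\gamma\in\Gamma$. A M\"obius map depends continuously on the images of three distinct points. So $C_\gamma$ tends to the identity as $\gamma\to0$, and $C$ extends to a one-parameter group $(C_x)_{x\in\R}$. The map $\Bc(x):=R(x)C_x$ and any $u$ spanning $\xi(0)$ have the required properties.
\end{proof}

\begin{lem}\label{lem:leaving}
Let $b=\{-J\alpha\}$ with $J\in\N$, and let $\lambda=\{l\alpha\}\notin\Lab_b$ with $l<0$. For a convergent $p/q$, put $\delta:=p-q\alpha$. If $q$ is large and $q|\delta|<\frac12$, then $\lambda+\delta\in\Lab_{b+\delta}$.
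\end{lem}

\begin{proof}
Let $Y$ be the nodal graph at energy $E$ given by Theorem~\ref{thm:nodal}. It is strictly decreasing.

\underline{Step 1:} We describe the dynamics of $f_b$ at energies near $E$. Take $\Bc$ from Lemma~\ref{lem:conjugacy}. For $v\in\R^2$, let $\pi a(x,v)$ be the square of the first component of $\Bc(x)v$. If $v\neq0$, then $a(x,v)$ and $a(x+\alpha,v)$ cannot both vanish. So the quadratic form $\int_0^1a(x,v)\,dx$ is positive definite. After multiplying $\Bc$ on the right by a constant matrix, we may assume that this form is $\rho\|v\|^2$ with $\rho>0$, and that $u=e(0)$.

Let $h_x:\R\to\R$ be the lift of the projective action of $\Bc(x)$ with $h_x(0)=Y(x)$. These maps are uniformly bi-Lipschitz. In the coordinate $\theta=h_x^{-1}(y)$, the map $F_x$ is the identity. At energy $E+\varepsilon$, one step is the action of $\mathbf 1+\varepsilon\Bc(x)^{-1}U\Bc(x)$, namely
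\[
\theta\mapsto\theta+\varepsilon\,a(x,e(\theta))+O(\varepsilon^2).
\]
The Birkhoff averages of $a(\cdot,e(\theta))$ converge to $\rho$ uniformly in $x$ and $\theta$. Cutting an orbit into blocks of a large fixed length, we get
\begin{equation}\label{eq:averaging}
\theta_n-\theta_0=n\varepsilon(\rho+o(1))\qquad\text{as }n\to\infty\text{ and }\varepsilon\to0.
\end{equation}
This is uniform in the orbit, and no relation between $n$ and $\varepsilon$ is required. In particular,
\begin{equation}\label{eq:slope}
N_b(E+\varepsilon)-\lambda=\varepsilon(\rho+o(1)).
\end{equation}

\underline{Step 2:} For large $q$, we have $b':=b+\delta=\{-(J+q)\alpha\}$ and $\lambda+\delta=\{(l-q)\alpha\}$. Assume that $\lambda+\delta\notin\Lab_{b'}$. Then $f_{b'}$ has a nodal graph at an energy $E'=E+\varepsilon$ with $N_{b'}(E')=\lambda+\delta$. By \eqref{eq:lipschitz}, $N_b(E')$ lies between $\lambda$ and $\lambda+\delta$. Since $N_b^{-1}(\lambda)$ is the single point $E$, we get $\varepsilon\delta\geq0$, and $\varepsilon\to0$ as $q\to\infty$. By \eqref{eq:slope},
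\begin{equation}\label{eq:half}
q|\varepsilon|\rho\leq(1+o(1))\,q|\delta|\leq\tfrac12+o(1).
\end{equation}

Put $x_n:=b'+n\alpha$ and define
\[
z_0:=Y(b)\in\Z,\qquad z_{n+1}:=P_{E'-f_{b'}(x_n)}(z_n)+m.
\]
The phase $x_0$ is a jump of $f_{b'}$, and $x_{q+J}\in\Z$. The orbit $(z_n)$ differs from the nodal graph of $f_{b'}$ by integers, so $z_{q+J}\in\Z$. Also $Y(x_{q+J})\in\Z$. We reach a contradiction by showing that
\begin{equation}\label{eq:contradiction}
0<|z_{q+J}-Y(x_{q+J})|<1.
\end{equation}

If $\delta>0$, then $z_0>Y(x_0)$ and $E'-f_{b'}\geq E-f_b$. Hence $z_n>Y(x_n)$ for all $n$. If $\delta<0$, all three inequalities are reversed. This proves the lower bound.

For the upper bound, let $q>J$. If $0<n<q+J$ and $n\neq q$, then the distance from $x_n$ to $b+\Z$ equals the distance from $(n-q)\alpha$ to $\Z$. This exceeds $|\delta|$ by the best approximation property of convergents. So $f_{b'}(x_n)=f_b(x_n)$ for these $n$. At $n=0$ the potential is irrelevant, because $z_0\in\Z$.

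Therefore \eqref{eq:averaging} applies to the first $q$ steps, with $\theta_0=h_{b'}^{-1}(Y(b))=o(1)$. By \eqref{eq:half}, $|\theta_q|\leq\frac23$ for large $q$. Thus $|z_q-Y(x_q)|\leq1-c$ with $c>0$ independent of $q$.

In the last $J$ steps, $f_{b'}$ can differ from $f_b$ only at $x_q=b+p$, where $Y$ is an integer. So at energy $E$ these steps preserve each of the graphs $Y+i$, $i\in\Z$. They are uniformly bi-Lipschitz, $J$ is fixed, and $E'\to E$. This proves the upper bound in \eqref{eq:contradiction} for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moving}]
Write $t\in l_0\alpha+\Z$, and let $I\subseteq I_t$ be an open interval. Choose $J>|l_0|$ with $b:=\{-J\alpha\}\in I$. Then $t+b=\{(l_0-J)\alpha\}$ with $l_0-J<0$.

Of any two consecutive convergents, at least one satisfies $q|p-q\alpha|<\frac12$. So if $t+b\notin\Lab_b$, then Lemma~\ref{lem:leaving} provides a point $b'=\{-(J+q)\alpha\}\in I$ with $t+b'\in\Lab_{b'}$. In that case we replace $b$ by $b'$. Now Lemma~\ref{lem:splitting} gives an open subinterval of $I$ on which the gap with the moving label is open. Since $I$ was arbitrary, the theorem follows.
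\end{proof}

\appendix
\renewcommand{\thesection}{\Roman{section}}

\section{A missing label outside $\Gamma$}\label{app:example}

The windows counted in Theorem~\ref{thm:main}~(a) lose a label in $\Gamma$. The following example shows that the other labels in \eqref{eq:labels} can be lost as well.

\begin{prop}
Let $V\in(0,4)$ be transcendental and $\beta=\frac12$. Then $1-\beta\notin\Lab_{\alpha,\beta,V}$ for uncountably many irrational $\alpha$.
\end{prop}

\begin{proof}
The function $f=f_{1/2}$ satisfies $f(x+\frac12)=V-f(x)$. Hence $N_f(V-E)=1-N_f(E)$, and $N_f^{-1}(\frac12)$ is symmetric about $V/2$. It suffices to choose $\alpha$ such that $E:=V/2$ lies in the spectrum.

Let $\Sigma:=\mathrm{diag}(1,-1)$, so that $\Sigma M_s\Sigma=-M_{-s}$. Then $A_x=\pm\Sigma^{\lfloor2x\rfloor}M_E\Sigma^{\lfloor2x\rfloor}$. For $\alpha<\frac12$, the letters $\lfloor2(n+1)\alpha\rfloor-\lfloor2n\alpha\rfloor$ form a Sturmian word of slope $2\alpha$. Assign $W_0:=M_E$ to the letter $0$ and $W_{-1}:=\Sigma M_E$ to the letter $1$. The product along any factor of this word then has the same norm as the corresponding transfer matrix.

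Write $2\alpha=[0;c_1+1,c_2,c_3,\ldots]$. The standard words $s_{-1}=1$, $s_0=0$, $s_n=s_{n-1}^{c_n}s_{n-2}$ are factors of the Sturmian word \cite[Sec.~2.2]{Lot02}. Their matrices satisfy $W_n=W_{n-2}W_{n-1}^{c_n}$. We choose the digits recursively so that
\[
\det W_{2k-1}=-1,\qquad\det W_{2k}=1,\qquad|\tr W_{2k}|<2.
\]
This holds for $k=0$. Suppose that it holds for some $k$. The trace of $W_{2k}$ is a monic integer polynomial of positive degree in $E$, so it is transcendental. Thus $W_{2k}$ is conjugate to a rotation by an angle $\vartheta\notin\pi\Q$.

The matrices $W_{2k-1}W_{2k}^c$, $c\in\N$, are therefore bounded, and their traces have the form $a\cos(c\vartheta+\vartheta_0)$. So there are infinitely many $c_{2k+1}>k$ for which $\|W_{2k+1}\|\leq c_{2k+1}$ and $\tr W_{2k+1}$ is as small as we wish. By the Cayley--Hamilton theorem, $W_{2k+1}^2=\mathbf 1+(\tr W_{2k+1})W_{2k+1}$, which is close to $\mathbf 1$. With $c_{2k+2}:=2$, the matrix $W_{2k+2}$ is close to $W_{2k}$, and the recursion continues.

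The word $s_{2k+1}$ has length at least $c_{2k+1}$. Hence the transfer matrices do not grow at a uniform exponential rate, and $E\in\sigma(H_f)$ by Proposition~\ref{prop:standard}~(b). There were infinitely many choices at each step, so we obtain uncountably many $\alpha$.
\end{proof}

\end{document}
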